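\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\DeclareMathOperator{\Var}{Var}

\title{Ripples, Cheeger's constant and the Helffer--Nier conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Helffer and Nier (2005) conjectured that the kinetic Fokker--Planck operator with potential $V$ has compact resolvent if and only if the associated Witten Laplacian does. We show that this is false in every dimension, and that in the plane it is false even for polynomials. In fact, by attaching narrow ripples at infinity to any smooth Gibbs density, we destroy the exponential relaxation of the Langevin dynamics, for every friction, while keeping the Poincar\'e inequality, the Cheeger inequality and the compactness of the resolvent of the Witten Laplacian. There are counterexamples whose Hessian grows as slowly as one wishes.

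On the line, we find what should replace the conjecture. For an arbitrary smooth confining potential, we give necessary and sufficient conditions for exponential relaxation and for compactness of the resolvent. They involve no derivatives of $V$: one needs a Cheeger inequality, and a bound for the mean of $e^{-V}$ over a short interval in terms of its values at the endpoints.
\end{abstract}

\maketitle

\section{Introduction}
The Langevin equation is the basic model for a particle which moves in a force field and exchanges energy with a heat bath. It is also a standard tool for sampling from a density $\rho=e^{-V}$ in molecular dynamics and statistics. In both settings, one needs to know which potentials $V$ force the dynamics to reach equilibrium exponentially fast.
\medskip

Throughout, $V\in C^\infty(\R^d)$ is real and $\gamma>0$ is a friction parameter. We write $H(x,v)=V(x)+\frac12|v|^2$, $d\mu=\rho\,dx$ and $\nu=\mu\otimes M$, where $M$ is the standard Gaussian measure in $v$. The generator of the dynamics is
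\begin{equation*}
L=T+\gamma S,\qquad T=v\cdot\nabla_x-\nabla V\cdot\nabla_v,\qquad S=\Delta_v-v\cdot\nabla_v .
\end{equation*}
We regard $L$ as an operator on $L^2(\nu)$, defined by closure from $C_c^\infty(\R^{2d})$. It generates a contraction semigroup $P_t$. After conjugating by $e^{-H/2}$ and reversing $v$, the operator $-L$ becomes the \emph{kinetic (or Kramers) Fokker--Planck operator}
\begin{equation*}
K_V=v\cdot\nabla_x-\nabla V\cdot\nabla_v+\gamma\Big(-\Delta_v+\frac{|v|^2}{4}-\frac d2\Big)
\end{equation*}
on $L^2(\R^{2d})$. Unlabelled norms and inner products are those of $L^2(\nu)$.

\begin{definition}
We call $V$ \emph{confining} if $e^{-V}$ is integrable. In this case we add a constant to $V$ so that $\mu$ is a probability measure, let $L^2_0$ be the space of mean zero functions in $L^2(\nu)$, and define the \emph{relaxation time}
\begin{equation*}
\trel=\inf\big\{t>0:\ \|P_tu\|\le\tfrac12\|u\|\ \text{ for all } u\in L^2_0\big\}.
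\end{equation*}
Thus $\trel<\infty$ exactly when $P_t$ decays exponentially on $L_0^2$.
\end{definition}

The operator $L$ is neither elliptic nor self-adjoint, and it dissipates only in $v$. It is therefore natural to compare it with the overdamped dynamics, which is governed by the form $\int|\nabla u|^2d\mu$. The operator of this form is unitarily equivalent to the \emph{Witten Laplacian}
\begin{equation*}
\Delta_V=-\Delta+\tfrac14|\nabla V|^2-\tfrac12\Delta V\quad\text{on } L^2(\R^d).
\end{equation*}
For confining $V$ and $p\in\{1,2\}$, let $C_p(V)\in(0,\infty]$ be the best constant in
\begin{equation*}
\inf_{c\in\R}\int|u-c|^p\,d\mu\le C_p(V)\int|\nabla u|^p\,d\mu
\end{equation*}
for smooth real $u$ with compactly supported gradient. Then $C_2$ is the Poincar\'e constant, and it is finite if $\Delta_V$ has compact resolvent. By the coarea formula, $1/C_1$ is the \emph{Cheeger constant}
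\begin{equation*}
h=\inf_U\frac{\int_{\partial U}\rho}{\min\{\mu(U),1-\mu(U)\}},
\end{equation*}
where $U$ ranges over the nonempty proper open sets with smooth compact boundary.

\subsection{History}
H\'erau and Nier \cite{HerauNier} related the spectrum of $K_V$ to that of $\Delta_V$ for potentials which behave like homogeneous functions at infinity. Helffer and Nier then proved that, for any smooth $V$, compactness of the resolvent of $K_V$ implies that of $\Delta_V$. They proposed that the converse also holds \cite[Theorem 1.1 and Conjecture 1.2]{HN}.

\begin{conjecture}[Helffer--Nier]\label{conj}
The operator $K_V$ has compact resolvent if and only if $\Delta_V$ has compact resolvent.
\end{conjecture}

The conjecture has been confirmed under symbol-type conditions in \cite{HN}, under conditions on the Hessian by Li \cite{Li1,Li2}, for polynomials of degree at most two by Ben Said, Nier and Viola \cite{BNV}, and for a class of polynomials of higher degree by Ben Said \cite{BenSaid}. We are not aware of an earlier counterexample.
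\medskip

There is a parallel question for the rate of convergence. Exponential relaxation implies the Poincar\'e inequality; more precisely, Eberle and L\"orler \cite{EL} showed that $\trel\gtrsim\sqrt{C_2}$. In the other direction, the theory of hypocoercivity of Villani \cite{Villani} and Dolbeault, Mouhot and Schmeiser \cite{DMS} gives exponential relaxation if $C_2<\infty$ and
\begin{equation}\label{hess}
|\nabla^2V|\le C(1+|\nabla V|).
\end{equation}
Later work has produced sharp rates and has admitted singular potentials; see for instance \cite{AAMN,BGH,CLW}. These results still place conditions on the derivatives of $V$. This leaves two questions. Does the Poincar\'e inequality suffice by itself? If it does not, what is the correct condition?
\medskip

Our approach comes from a different subject. In their study of phase retrieval, Alaifari, Pineau, Taylor and Wellershoff \cite{APTW} add to a spectrogram a train of small bumps, or \emph{ripples}, which escape to infinity. Each ripple is almost disconnected from the rest and supplies a test function, so an arbitrarily small perturbation makes the Cheeger constant vanish. They complement this with stability theorems obtained by gluing local estimates along overlaps. We use both ideas. Our ripples, however, must be disconnected for one dynamics and well connected for the other. We achieve this by making them very narrow. An overdamped particle leaves a narrow well almost at once. A kinetic particle must first acquire enough energy, and the time that this takes does not depend on the width of the well. This last effect goes back to Kramers' analysis of the low friction regime \cite{Kramers}.

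\subsection{Main results}
Our first theorem disproves Conjecture~\ref{conj} and shows that the Poincar\'e inequality does not imply exponential relaxation.

\begin{theorem}[Dense counterexamples]\label{thm:dense}
Let $d\ge1$, let $V_0$ be confining, and let $R>0$ and $0<\epsilon<1$. There is a smooth $V\le V_0$, equal to $V_0$ on $B(0,R)$ and with $\int(e^{-V}-e^{-V_0})\le\epsilon$, such that the following hold.
\begin{enumerate}[(i)]
\item $C_p(V)\le(1+\epsilon)C_p(V_0)+\epsilon$ for $p=1,2$. If $\Delta_{V_0}$ has compact resolvent, then so does $\Delta_V$.
\item For every $\gamma>0$, we have $\trel=\infty$ and the resolvent of $K_V$ is not compact.
\end{enumerate}
Moreover, given any nondecreasing unbounded $\omega:[0,\infty)\to[1,\infty)$, there is a confining $V$ which satisfies (ii), for which $\Delta_V$ has compact resolvent, and for which $|\nabla^2V(x)|\le\omega(|x|)$ for all large $|x|$.
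\end{theorem}

In particular, the constant in \eqref{hess} cannot be replaced by any function tending to infinity. Much of the work on Conjecture~\ref{conj} concerns polynomials, which need not be confining. The same mechanism occurs in that class.

\begin{theorem}[A polynomial counterexample]\label{thm:poly}
Let $V(x_1,x_2)=x_1^3x_2^3-3x_1x_2$. Then $\Delta_V$ has compact resolvent, and $K_V$ does not have compact resolvent for any $\gamma>0$.
\end{theorem}

The quantity which detects our ripples is the \emph{well ratio} of a nonempty bounded open set $\Omega\subset\R^d$,
\begin{equation*}
q(\Omega)=\frac{\mu(\Omega)}{|\Omega|\,\max_{\partial\Omega}\rho}.
\end{equation*}
We will see that, in every dimension, exponential relaxation requires a positive Cheeger constant and bounded well ratios. On the line there is no other obstruction.

\begin{theorem}[Characterization on the line]\label{thm:line}
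Let $d=1$, let $V$ be confining and let $\gamma>0$.
\begin{enumerate}[(i)]
\item We have $\trel<\infty$ if and only if
\begin{equation}\label{gapcond}
h>0\qquad\text{and}\qquad\sup_{|I|\le1}q(I)<\infty,
\end{equation}
where $I$ ranges over open intervals. If $1/h$ and this supremum are at most $A$, then $\trel$ is bounded in terms of $A$ and $\gamma$ only.
\item The operator $K_V$ has compact resolvent if and only if
\begin{gather}
\lim_{x\to+\infty}\frac{\mu((x,\infty))}{\rho(x)}=\lim_{x\to-\infty}\frac{\mu((-\infty,x))}{\rho(x)}=0,\label{K1}\\
\limsup_{|a|\to\infty}\ \sup_{0<\ell\le1}q\big((a,a+\ell)\big)\le1.\label{K2}
\end{gather}
\end{enumerate}
\end{theorem}

This is a kinetic counterpart of the criteria of Muckenhoupt \cite{Muck} and Bobkov and Houdr\'e \cite{BH} for the Poincar\'e and Cheeger inequalities on the line.

\begin{remark}
Adding a bounded function $W$ to $V$ changes $h$ and $q$ by a factor of at most $e^{\sup W-\inf W}$. Hence, on the line, exponential relaxation survives every smooth bounded perturbation, however rapidly it oscillates. Compactness does not. For $V(x)=x^2+\sin(x^3)$, the operator $\Delta_V$ has compact resolvent and $\trel<\infty$. However, on the intervals between consecutive solutions of $\sin(x^3)=1$, the well ratios tend to $\frac1{2\pi}\int_0^{2\pi}e^{1-\sin\theta}d\theta>1$, so \eqref{K2} fails.
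\end{remark}

\begin{remark}
For $d\ge2$ we prove necessary conditions but no characterization. We also do not decide Conjecture~\ref{conj} for polynomials which are bounded below.
\end{remark}

\section{Instability: Ripples which trap the kinetic dynamics}
In this section we identify the two obstructions and then build potentials which exhibit one of them. We start with some general properties of $L$.
\medskip

By \cite[Proposition 5.5]{HN}, for every smooth $V$ the closure of $K_V$ from $C_c^\infty$ is maximal accretive. Thus $L$ is maximal dissipative, and integration by parts gives
\begin{equation}\label{diss}
\operatorname{Re}\langle Lu,u\rangle=-\gamma\|\nabla_vu\|^2,\qquad u\in D(L).
\end{equation}
Let $\Theta u(x,v)=u(x,-v)$. The operator $\Theta L\Theta$ is maximal dissipative and is contained in the dissipative operator $L^*$. Therefore
\begin{equation}\label{sym}
L^*=\Theta L\Theta .
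\end{equation}
It follows that $D(L)$ consists of all $u\in L^2(\nu)$ for which the distribution $Lu$ lies in $L^2(\nu)$. For real $u\in C_c^\infty$ we have
$$\langle Lu,u_+\rangle=-\gamma\int_{u>0}|\nabla_vu|^2d\nu\le0,$$
and the inequality $\langle Lu,u_+\rangle\le0$ extends to real $u\in D(L)$. Hence $(\lambda-L)u\le0$ with $\lambda>0$ forces $u\le0$, so $P_t$ preserves positivity. If $V$ is confining, then $P_t1=P_t^*1=1$, and $P_t$ is a contraction for the $L^1(\nu)$ norm.

\begin{proposition}\label{prop:obs}
Let $V$ be confining.
\begin{enumerate}[(i)]
\item If $\trel<\infty$, then $4h\,\trel\ge1$, and $q(\Omega)\le C_d(1+\gamma\trel)^2$ whenever $\mu(\Omega)\le\frac12$.
\item Suppose that $K_V$ has compact resolvent. If $U_n$ are nonempty open sets with smooth compact boundary and $\mu(U_n)\to0$, then $\mu(U_n)=o(\int_{\partial U_n}\rho)$. If $\mu(\Omega_n)\to0$, then $\limsup q(\Omega_n)\le1$.
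\end{enumerate}
\end{proposition}

The bound on $h$ is a continuous analogue of the conductance bound for lifted Markov chains \cite{CLP}. The argument is modelled on Ledoux's proof of Buser's inequality \cite{Ledoux}, but needs no curvature assumption.

\begin{proof}
Let $g\in D(L)$ satisfy $0\le g\le1$. Since $g-P_tg=-\int_0^tP_sLg\,ds$, we have
\begin{equation}\label{basic}
\|g\|^2-\langle P_tg,g\rangle\le t\|Lg\|_{L^1(\nu)}.
\end{equation}
For $t>\trel$ the left side is at least $\frac12\Var_\nu(g)$. Hence, in case (i),
\begin{equation}\label{basic1}
\Var_\nu(g)\le2\trel\|Lg\|_{L^1(\nu)}.
\end{equation}
Integrating \eqref{basic} against $\lambda e^{-\lambda t}dt$ instead gives
$$\|g\|^2-\lambda\langle(\lambda-L)^{-1}g,g\rangle\le\lambda^{-1}\|Lg\|_{L^1(\nu)}.$$
If $g_n\ne0$ are such functions with $\nu(g_n\neq0)\to0$, then $g_n/\|g_n\|$ tends weakly to zero. Since $\lambda>0$ is arbitrary, in case (ii) we obtain
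\begin{equation}\label{basic2}
\|g_n\|^2=o\big(\|Lg_n\|_{L^1(\nu)}\big).
\end{equation}

First let $g=g(x)$ be a smooth approximation of $\mathbf 1_U$. Then $Lg=v\cdot\nabla g$, so $\|Lg\|_{L^1(\nu)}\le\int|\nabla g|\,d\mu$. We can make the last integral as close as we like to $\int_{\partial U}\rho$, and $\mu(g\ne\mathbf 1_U)$ as small as we like. Thus \eqref{basic1} gives $\mu(U)(1-\mu(U))\le2\trel\int_{\partial U}\rho$, which implies the bound on $h$. In the same way, \eqref{basic2} gives the claim about $U_n$.
\medskip

Next, given $\Omega$, put $k=\min_{\partial\Omega}V$, $m=e^{-k}|\Omega|$ and $q=q(\Omega)=\mu(\Omega)/m$. For $0<\delta\le1$, fix a smooth $\phi:\R\to[0,1]$ equal to $1$ on $(-\infty,-2\delta]$ and to $0$ on $[-\delta,\infty)$, and let
$$g=\mathbf 1_\Omega(x)\,\phi(H-k).$$
Since $H\ge k$ over $\partial\Omega$, we have $g\in C_c^\infty$. Since $TH=0$, we have $Tg=0$, and so
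$$Lg=\gamma\mathbf 1_\Omega\big(|v|^2\phi''(H-k)+(d-|v|^2)\phi'(H-k)\big).$$
On the support of $Lg$ we have $e^{-H}\le e^{2-k}$ and $|v|^2\le2(k-V)$. Using $(1+s)^{1+d/2}\le C_de^{s/2}$ for $s\ge0$ and the Cauchy--Schwarz inequality, we find
$$\|Lg\|_{L^1(\nu)}\le C_{d,\delta}\,\gamma e^{-k}\int_\Omega e^{(k-V)/2}dx\le C_{d,\delta}\,\gamma\, m\sqrt q .$$
On the other hand, $g=1$ when $x\in\Omega$, $V(x)\le k-3\delta$ and $|v|^2\le2\delta$. Therefore
$$\|g\|^2\ge c_{d,\delta}\,\mu\big(\Omega\cap\{V\le k-3\delta\}\big)\ge c_{d,\delta}\,m\,(q-e^{3\delta}).$$
If $\mu(\Omega)\le\frac12$, then $\Var_\nu(g)\ge\frac12\|g\|^2$, and \eqref{basic1} with $\delta=1$ yields $q-e^3\le C_d\gamma\trel\sqrt q$. This proves (i). In case (ii), \eqref{basic2} yields $(q(\Omega_n)-e^{3\delta})_+=o(\sqrt{q(\Omega_n)})$. Hence $\limsup q(\Omega_n)\le e^{3\delta}$, and we let $\delta\to0$.
\end{proof}

We now construct the ripples. Fix $b\in C_c^\infty(B(0,1))$ with $0\le b\le1$ and $b=1$ on $B(0,\frac12)$. Take any points $a_n$ with $|a_1|\ge R+1$ and $|a_{n+1}|\ge|a_n|+3$, and set
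$$r_n=\Big(1+\sup_{B(a_n,1)}|\nabla V_0|\Big)^{-1},\qquad \eta_n=c\,\epsilon\,e^{-2n},$$
where $c\in(0,1]$ depends only on $d$. Define
\begin{equation}\label{ripples}
V(x)=V_0(x)-\sum_{n\ge1}n\,b\Big(\frac{x-a_n}{\eta_nr_n}\Big).
\end{equation}
The $n$-th ripple lives on $B_n=B(a_n,\eta_nr_n)$. The larger balls $B_n^*=B(a_n,r_n)$ are pairwise disjoint, and $|V_0-V_0(a_n)|\le1$ on $B_n^*$.

\begin{lemma}\label{lem:ripple}
If $c$ is small enough, then the following hold for all $n\geq 1$.
\begin{enumerate}
\item (Negligible mass.) For $p=1,2$ and smooth $u$,
$$\int_{B_n}|u|^pe^{-V}\le\epsilon e^{-n}\int_{B_n^*}\big(|u|^p+|\nabla u|^p\big)e^{-V_0}.$$
\item (Large well ratio.) For the potential $V$, we have $q(B_n)\ge2^{-d}e^{n-2}$.
\end{enumerate}
\end{lemma}

We first deduce the theorem, and prove the lemma afterwards.

\begin{proof}[Proof that Lemma~\ref{lem:ripple} implies Theorem~\ref{thm:dense}]
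Let $N\ge0$. Outside $\bigcup_{n>N}B_n$ we have $e^{-V}\le e^Ne^{-V_0}$. Summing (1) over $n>N$, we get
\begin{equation}\label{compare}
\int|u|^pe^{-V}\le e^N\int|u|^pe^{-V_0}+\epsilon e^{-N}\int\big(|u|^p+|\nabla u|^p\big)e^{-V_0}.
\end{equation}
The case $N=0$, $u=1$ gives the bound on $\int(e^{-V}-e^{-V_0})$. The case $N=0$, applied to $u$ minus a constant, gives the bound on $C_p(V)$, because $e^{-V_0}\le e^{-V}$.

Recall that $\Delta_V$ has compact resolvent exactly when every sequence in $C_c^\infty$ which is bounded in $W^{1,2}(e^{-V}dx)$ has a Cauchy subsequence in $L^2(e^{-V}dx)$. Such a sequence is also bounded in $W^{1,2}(e^{-V_0}dx)$. If $\Delta_{V_0}$ has compact resolvent, a subsequence is therefore Cauchy in $L^2(e^{-V_0}dx)$. Applying \eqref{compare} to differences, with $N$ arbitrarily large, shows that it is Cauchy in $L^2(e^{-V}dx)$. This proves (i).

The balls $B_n$ are disjoint, so $\mu(B_n)\to0$, while $q(B_n)\to\infty$ by (2). Thus (ii) follows from Proposition~\ref{prop:obs}.
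\medskip

For the last assertion, choose a smooth nondecreasing unbounded function $\kappa$ on $[0,\infty)$ with $\kappa(r)=r$ near $0$, $\kappa'\le1$ and $\kappa(r+2)^2=o(\omega(r))$. Up to an additive constant, let $V_0(x)=\int_0^{|x|}\kappa$. Then $V_0$ is confining, its Hessian is bounded and $|\nabla V_0|\to\infty$. Hence the potential of $\Delta_{V_0}$ tends to infinity, and $\Delta_{V_0}$ has compact resolvent. The Hessian of the $n$-th ripple is at most $Cn\eta_n^{-2}(1+\kappa(|a_n|+1))^2$. Since $\eta_n$ does not depend on $a_n$, we can take the $a_n$ successively so far out that this is at most $\frac12\omega(|a_n|-1)$. Then $|\nabla^2V(x)|\le\omega(|x|)$ for large $|x|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ripple}]
Let $B$ be the unit ball and $0<\eta\le1$. By H\"older's inequality and the embedding $W^{1,1}(B)\subset L^{d/(d-1)}(B)$,
$$\int_{\eta B}|u|\le C_d\,\eta\int_B(|u|+|\nabla u|).$$
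Applying this to $|u|^2$ gives the same bound with squares. We rescale to $B_n^*$, using $r_n\le1$ and $|V_0-V_0(a_n)|\le1$, and find
$$\int_{B_n}|u|^pe^{-V}\le C_d\,e^{n+2}\eta_n\int_{B_n^*}\big(|u|^p+|\nabla u|^p\big)e^{-V_0}.$$
This gives (1) for small $c$. For (2), note that $e^{-V}\ge e^{n-1-V_0(a_n)}$ on the ball concentric with $B_n$ of half the radius, whereas $e^{-V}\le e^{1-V_0(a_n)}$ on $\partial B_n$.
\end{proof}

A polynomial cannot contain a train of isolated ripples. It can, however, have a valley of fixed depth which narrows as it runs to infinity, and pieces of this valley serve the same purpose.

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Write $V=p(x_1x_2)$ with $p(s)=s^3-3s$. The one-dimensional Witten Laplacian $\Delta_p$ is nonnegative, and it has discrete spectrum because its potential tends to infinity. An element of its kernel must be a multiple of $e^{-p/2}$, which is not in $L^2(\R)$. Hence $\Delta_p\ge\lambda_0$ for some $\lambda_0>0$. Rescaling in each variable with the other held fixed gives, for $\psi\in C_c^\infty(\R^2)$,
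$$\int\big|(\nabla+\tfrac12\nabla V)\psi\big|^2dx\ge\lambda_0\int(x_2^2+x_1^2)|\psi|^2dx .$$
The left side is the form of $\Delta_V$, and together with $\int|\psi|^2$ it also controls $\psi$ in $W^{1,2}_{\mathrm{loc}}$. By Rellich's theorem, $\Delta_V$ has compact resolvent.
\medskip

On $[-1,\infty)$ we have $p\ge p(1)=-2$, and $p(-1)=2$. Let $\phi$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Let $0\neq\zeta\in C_c^\infty(-1,1)$, and for $n\ge1$ put
$$u_n=\mathbf 1_{\{x_1x_2>-1\}}\,\phi(H)\,\zeta(x_2-3n).$$
On the support of $u_n$, the product $s=x_1x_2$ lies in a fixed compact subset of $(-1,\infty)$, and $|v|^2\le6$. Thus the $u_n$ belong to $C_c^\infty$ and have disjoint supports. The operator $T$ acts only on the last factor, producing $v_2\zeta'$. Hence $|Lu_n|\le C$, with $C$ independent of $n$. Changing variables from $x_1$ to $s$ shows that $\nu(\operatorname{supp}u_n)\le C/n$ and $\|u_n\|^2\ge c/n$. So $u_n/\|u_n\|$ is an orthonormal sequence which is bounded in the graph norm of $L$, and the resolvent is not compact.
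\end{proof}

\section{Stability: Arbitrary potentials on the line}
We turn to Theorem~\ref{thm:line}. The necessity of the conditions is contained in Proposition~\ref{prop:obs}. The only case not covered there is that of intervals with $|I|\le1$ and $\mu(I)>\frac12$. These contain the median of $\mu$, so they lie in a fixed compact set, on which $q$ is bounded. It remains to prove sufficiency, and we must do so without estimating any derivative of $V$.

\subsection{Reduction to a stationary inequality}
The following lemma holds in every dimension. It rests on the symmetry \eqref{sym}, which was used in \cite{HHS} to show that low-lying eigenvalues are real. We also use Wei's form of the Gearhart--Pr\"uss theorem \cite[Theorem 1.3]{Wei}: if $\mathcal A$ is maximal accretive on a Hilbert space and $\|(\mathcal A-i\xi)u\|\ge\psi\|u\|$ for all $\xi\in\R$ and $u\in D(\mathcal A)$, then $\|e^{-t\mathcal A}\|\le e^{\pi/2-t\psi}$.

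\begin{lemma}\label{lem:red}
Let $V$ be confining. If $\|u\|\le\Lambda\|Lu\|$ for all $u\in D(L)\cap L_0^2$, then $\trel\le5(\Lambda+\gamma^{-1})$.
\end{lemma}

\begin{proof}
Let $u\in D(L)\cap L^2_0$, $\xi\in\R$ and $f=(L-i\xi)u$. If $|\xi|\le1/(2\Lambda)$, then the hypothesis gives $\|u\|\le2\Lambda\|f\|$.

Suppose that $|\xi|>1/(2\Lambda)$. By \eqref{sym}, both $\langle\Theta Lu,u\rangle$ and $\langle\Theta u,u\rangle$ are real. Taking the imaginary part of $\langle\Theta f,u\rangle$, we get $|\xi|\,|\langle\Theta u,u\rangle|\le\|f\|\|u\|$. Let $u_{\rm odd}$ be the part of $u$ which is odd in $v$. By the Gaussian Poincar\'e inequality and \eqref{diss},
$$\|u_{\rm odd}\|^2\le\|\nabla_vu\|^2\le\gamma^{-1}\|f\|\|u\|.$$
Since $\|u\|^2=\langle\Theta u,u\rangle+2\|u_{\rm odd}\|^2$, we conclude that $\|u\|\le2(\Lambda+\gamma^{-1})\|f\|$. This bound therefore holds for all $\xi$, and we apply Wei's theorem on $L_0^2$.
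\end{proof}

\subsection{Averages over energy shells}
From now on $d=1$. Fix $u\in C_c^\infty(\R^2)$, and write
$$G=|Lu|^2+|\partial_vu|^2,\qquad G_E(x)=\int_{\{v:\ E\le H(x,v)\le E+3\}}G(x,v)\,dv .$$
Fix $0<\delta\le1$ and a nonnegative $\chi\in C_c^\infty(\delta,2\delta)$ with $\int\chi=1$. When $V(x)\le E$, define
$$m_E(x)=\int_0^\infty u(x,v)\,\chi(H-E)\,v\,dv .$$
Since $v\,dv=dH$, this is an average of $u(x,\cdot)$ over the shell
$$\Sigma_E(x)=\{v>0:E+\delta\le H\le E+2\delta\}.$$
The point of this choice is that $V'$ drops out of the formula for $m_E'$. For an interval $J$ on which $V\le E$, we put
$$w_E=\sqrt{1+E-V},\qquad\sigma_E(J)=\int_Jw_E\,dx .$$
As $1\le\sqrt{1+s}\le e^s$ for $s\ge0$,
\begin{equation}\label{length}
|J|\le\sigma_E(J)\le e^E\mu(J).
\end{equation}
Note also that
\begin{equation}\label{sumE}
\sum_{E\in\delta\Z}e^{-E}\int_\R G_E\,dx\le C_\delta\int G\,d\nu .
\end{equation}

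\begin{lemma}\label{lem:shell}
Let $J$ be a bounded interval on which $V\le E$, and let $\sigma=\sigma_E(J)>0$. With implicit constants depending only on $\gamma$, $\delta$ and $\chi$, we have the following.
\begin{enumerate}
\item (Transport along a shell.) For $x,y\in J$,
$$|m_E(x)-m_E(y)|^2\lesssim\sigma\int_JG_E .$$
\item (Passage between shells.) If $\delta=1$, then
$$\sup_J|m_E-m_{E+1}|^2\lesssim(\sigma+\sigma^{-1})\int_J(G_E+G_{E+1}).$$
\item (The lowest shell.) If $\delta=1$ and $0\le E-V(x)\le1$, then
$$\int|u(x,v)-m_E(x)|^2dM(v)\lesssim\int G(x,v)\,dM(v).$$
\item (Size.) We have
$$\sup_J|m_E|^2\lesssim\sigma^{-1}\int_J\int_{\Sigma_E(x)}v^2|u|^2\,dv\,dx+\sigma\int_JG_E .$$
\end{enumerate}
\end{lemma}

\begin{proof}
On $\Sigma_E(x)$ we have $v\approx w_E(x)$, and $|\Sigma_E(x)|\lesssim1/w_E(x)$. The function $\Phi=\mathbf 1_{\{v>0\}}\chi(H-E)$ is smooth where $V<E+\delta$, and there $T\Phi=0$. Since $\int\partial_v(u\Phi)\,dv=0$, we obtain
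$$m_E'=\int T(u\Phi)\,dv=\int\Phi\,(Lu-\gamma Su)\,dv=\int\big(\Phi\,Lu+\gamma(\partial_v\Phi+v\Phi)\,\partial_vu\big)\,dv .$$
Now $|\Phi|+|\partial_v\Phi|+|v\Phi|\lesssim w_E$. Thus $|m_E'|^2\lesssim w_EG_E$, and (1) follows from the Cauchy--Schwarz inequality.

If $\delta=1$, then $m_E$ and $m_{E+1}$ are both averages of $u(x,\cdot)$ over the interval $\{v>0:E+1\le H\le E+3\}$, whose length is $O(1/w_E)$. Therefore $w_E|m_E-m_{E+1}|^2\lesssim G_E$. Integrating over $J$, we find a point of $J$ at which $|m_E-m_{E+1}|^2\lesssim\sigma^{-1}\int_JG_E$. We then apply (1) at the levels $E$ and $E+1$, noting that $\sigma_{E+1}(J)\le\sqrt2\,\sigma$. This proves (2).

In the situation of (3), the probability measure defining $m_E(x)$ is at most a constant multiple of $M$. So (3) follows from the Gaussian Poincar\'e inequality.

Finally, Jensen's inequality gives $w_E|m_E|^2\lesssim\int_{\Sigma_E}v^2|u|^2dv$. Integrating over $J$ and using (1) as before, we get (4).
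\end{proof}

\subsection{Gluing the shells}
The lemma says that $u$ is nearly constant on each short piece of a shell, and that the constants nearly agree on neighbouring pieces. We glue these estimates along the tree of components of the sublevel sets of $V$. This tree is familiar from the averaging theory of Freidlin and Wentzell \cite{FW}. The outcome is a kinetic Poincar\'e inequality in the spirit of \cite{AAMN}.

\begin{proposition}\label{prop:glue}
Suppose that $1/h\le A$ and that $q(I)\le A$ for $|I|\le1$, where $A\ge1$. Then, for all $u\in C_c^\infty(\R^2)$,
$$\Var_\nu(u)\le C(A,\gamma)\big(\|Lu\|^2+\|\partial_vu\|^2\big).$$
\end{proposition}

This completes the proof of Theorem~\ref{thm:line}(i). Indeed, the inequality extends to $D(L)$ by density and \eqref{diss}. For $u\in D(L)\cap L_0^2$ it then gives $\|u\|^2\lesssim\|Lu\|^2+\|Lu\|\|u\|$, so Lemma~\ref{lem:red} applies.

\begin{proof}
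We take $\delta=1$, and let implicit constants depend on $A$ and $\gamma$. For $k\in\Z$, put $\Gamma_k=\int_\R(G_k+G_{k+1})\,dx$. By \eqref{sumE}, it suffices to find a constant $c_0$ such that
$$\|u-c_0\|^2\lesssim\int G\,d\nu+\sum_ke^{-k}\Gamma_k .$$
Translate so that the median of $\mu$ is $0$. Testing the Cheeger constant on half-lines gives
\begin{equation}\label{half}
\mu((x,\infty))\le A\rho(x)\quad(x\ge0),\qquad\mu((-\infty,x))\le A\rho(x)\quad(x\le0).
\end{equation}
Since $\rho$ is integrable, each component of $\{V<k\}$ is a bounded interval, and $V=k$ at its endpoints.

Let $k_0$ be the least integer greater than $\log(4A)$. By \eqref{half}, $V<k_0$ on the closed interval between the first and third quartiles of $\mu$. For $k\ge k_0$, let $Z_k$ be the component of $\{V<k\}$ which contains $0$. Then $\mu(Z_{k_0})\ge\frac12$. It follows that $|Z_{k_0}|>1$, since otherwise $\mu(Z_{k_0})\le Ae^{-k_0}<\frac14$.

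For $x\in\R$, let $j(x)$ be the least integer greater than $V(x)$, and let $n(x)$ be the least $k\ge k_0$ with $x\in Z_k$. Then $j(x)\le n(x)$. With $c_0=m_{k_0}(0)$, we write
\begin{equation}\label{split}
u-c_0=\big(u-m_{j(x)}(x)\big)+\big(m_{j(x)}(x)-m_{n(x)}(x)\big)+\big(m_{n(x)}(x)-c_0\big).
\end{equation}
By Lemma~\ref{lem:shell}(3), the squared norm of the first term is $O(\int G\,d\nu)$.
\medskip

\emph{The second term: leaving the wells.} Call $Q=(J,k)$ a \emph{well} if $k\in\Z$, $J$ is a component of $\{V<k\}$, and $Q$ is not one of the pairs $(Z_k,k)$ with $k\ge k_0$. Every well satisfies
\begin{equation}\label{well}
e^k\mu(J)\lesssim\min\{1,|J|\}.
\end{equation}
Indeed, if $0\notin J$, then $e^k\mu(J)\le A$ by \eqref{half}. If $0\in J$, then $k<k_0$, so $e^k\mu(J)\le e^{k_0}$. In either case, $e^k\mu(J)=q(J)|J|\le A|J|$ when $|J|\le1$.

By \eqref{length} and \eqref{well}, $\sigma_k(J)+\sigma_k(J)^{-1}\lesssim|J|^{-1}$. Hence Lemma~\ref{lem:shell}(2) gives
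$$\sup_J|m_k-m_{k+1}|\lesssim\alpha_Q,\qquad\text{where}\quad\alpha_Q^2=\frac1{|J|}\int_J(G_k+G_{k+1}).$$
For $j(x)\le k<n(x)$, the component of $\{V<k\}$ containing $x$ is a well. By telescoping, the second term of \eqref{split} is $O(\Psi(x))$, where $\Psi=\sum_Q\alpha_Q\mathbf 1_J$.

We estimate $\Psi$ by the usual proof of Hardy's inequality. By monotone convergence, we may restrict all sums to a finite family of wells. Let $\beta_Q$ be the sum of $\alpha_{Q'}$ over those $Q'=(J',k')$ with $J'\supseteq J$ and $k'\ge k$. The wells containing a given point $x$ are nested and have distinct levels $k>V(x)$. Therefore $\Psi^2\le2\sum_Q\alpha_Q\beta_Q\mathbf 1_J$, and $\beta_Q\le\Psi$ on $J$. The latter gives
$$\sum_Q\beta_Q^2e^{-k}|J|\le\int\Psi(x)^2\sum_{k>V(x)}e^{-k}\,dx\lesssim\int\Psi^2d\mu .$$
Using the former, then \eqref{well} and the Cauchy--Schwarz inequality, we obtain
$$\int\Psi^2d\mu\lesssim\sum_Q\alpha_Q\beta_Qe^{-k}|J|\lesssim\Big(\sum_Q\alpha_Q^2e^{-k}|J|\Big)^{1/2}\Big(\int\Psi^2d\mu\Big)^{1/2}.$$
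Hence $\int\Psi^2d\mu\lesssim\sum_Q\alpha_Q^2e^{-k}|J|\le\sum_ke^{-k}\Gamma_k$.
\medskip

\emph{The third term: returning to the centre.} We claim that
\begin{equation}\label{chain}
|m_{n(x)}(x)-c_0|\lesssim\sum_{k=k_0}^{n(x)}\Gamma_k^{1/2}.
\end{equation}
We treat $x\ge0$; the case $x\le0$ is the same. Let $x_k$ be the right endpoint of $Z_k$. By \eqref{length} and \eqref{half},
$$\sigma_{k_0}(Z_{k_0})\le e^{k_0},\qquad\sigma_k([x_{k-1},x_k])\le eA\quad(k>k_0).$$
By Lemma~\ref{lem:shell}(1), the oscillation of $m_k$ on the corresponding closed interval is $O(\Gamma_k^{1/2})$. Moreover, $\sigma_k(Z_k)\ge|Z_{k_0}|>1$, so $\overline{Z_k}$ contains an interval $[y,x_k]$ with $\sigma_k([y,x_k])=1$. Lemma~\ref{lem:shell}(2) on this interval gives
$$|m_k(x_k)-m_{k+1}(x_k)|\lesssim\Gamma_k^{1/2}.$$
Alternating these two estimates proves \eqref{chain}.

By \eqref{half}, $\mu(\{x:n(x)=n\})\lesssim e^{-n}$. So, by Young's convolution inequality, the squared norm of the third term is at most a constant times
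$$\sum_{n\ge k_0}\Big(\sum_{k=k_0}^ne^{-(n-k)/2}\big(e^{-k}\Gamma_k\big)^{1/2}\Big)^2\lesssim\sum_ke^{-k}\Gamma_k .\qedhere$$
\end{proof}

\subsection{Compactness}
It remains to prove that \eqref{K1} and \eqref{K2} imply that the resolvent is compact. The idea is that, far from the origin, only a small fraction of each shell consists of particles of moderate speed.

\begin{proof}[Proof of sufficiency in Theorem~\ref{thm:line}(ii)]
For $u\in C_c^\infty(\R^2)$, put $\mathcal N=\|u\|^2+\int G\,d\nu$. By \eqref{diss}, $\mathcal N$ is controlled by the square of the graph norm. The Gaussian inequality
$$\int v^2|u|^2dM\le4\int|\partial_vu|^2dM+2\int|u|^2dM$$
gives $\|vu\|^2\le4\mathcal N$. Since $\partial_v$ and $[\partial_v,T]=\partial_x$ span the tangent space, H\"ormander's subelliptic estimate \cite{Hormander} bounds a Sobolev norm of $u$ of some positive order, on any compact set, by a multiple of $\mathcal N^{1/2}$. By Rellich's theorem, it suffices to prove that for every $\epsilon>0$ there is an $R$, independent of $u$, such that
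$$\int_{|x|>R}|u|^2d\nu\le\epsilon\,\mathcal N .$$
We treat the region $x>R$, $v>0$. The region $v<0$ is handled identically using the shells with $v<0$, and the region $x<-R$ follows by reflection.
\medskip

Fix $0<\delta\le1$ and $D\ge3$. The speeds with $v^2/2\le3\delta$ contribute $O(\sqrt\delta\,\mathcal N)$, by the Sobolev embedding in $v$. Those with $v^2/2\ge D$ contribute $O(\mathcal N/D)$. Every remaining point lies in a shell $\Sigma_E(x)$ with $E\in\delta\Z$ and
$$x\in Y_E:=\{x>R:\ \delta\le E-V(x)\le D\}.$$
The shells overlap only at their endpoints, and $|\Sigma_E|\le\sqrt{2\delta}$. Also,
$$\int_{\Sigma_E}|u|^2dv\le2|\Sigma_E||m_E|^2+2|\Sigma_E|^2\int_{\Sigma_E}|\partial_vu|^2dv .$$
Consequently, with an absolute constant $C$,
\begin{equation}\label{tail}
\int_{x>R,\,v>0}|u|^2d\nu\le C\big(\sqrt\delta+D^{-1}\big)\mathcal N+C\sum_{E\in\delta\Z}e^{-E}\int_{Y_E}|m_E|^2dx .
\end{equation}
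We choose $\delta$ and $D$ to make the first term small, and keep them fixed from now on.

We claim that, for large $R$, each component $J$ of $\{V<E\}$ which meets $Y_E$ contains an interval $J'\supseteq Y_E\cap J$ with
\begin{equation}\label{thin}
\sigma_E(J')\le1,\qquad|Y_E\cap J|\le\theta(R)\,\sigma_E(J'),
\end{equation}
where $\theta(R)\to0$ as $R\to\infty$, uniformly in $E$ and $J$. Let $\tau(R)=\sup_{x\ge R}\mu((x,\infty))/\rho(x)$, which tends to zero by \eqref{K1}.

Suppose first that $J\subset(R/2,\infty)$. By \eqref{length}, $|J|\le\sigma_E(J)\le\tau(R/2)\le1$. The function $e^{E-V}-1$ is nonnegative on $J$ and is at least $\delta$ on $Y_E$. Hence
$$\delta\,|Y_E\cap J|\le\int_J(e^{E-V}-1)\,dx=(q(J)-1)|J| .$$
By \eqref{K2}, we may take $J'=J$.

Otherwise $J\supseteq[R/2,R]$, so $\sigma_E(J)\ge1$ when $R\ge2$. Let $y=\inf(Y_E\cap J)$. Then $y\ge R$ and $V(y)\ge E-D$. By \eqref{length},
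$$|Y_E\cap J|\le\sigma_E\big(J\cap[y,\infty)\big)\le e^E\mu((y,\infty))\le e^D\tau(R).$$
For large $R$ this is at most $1$, and we extend $J\cap[y,\infty)$ to the left, inside $J$, until $\sigma_E(J')=1$. This proves the claim.
\medskip

By \eqref{thin} and Lemma~\ref{lem:shell}(4) on $J'$,
$$\int_{Y_E\cap J}|m_E|^2dx\lesssim\theta(R)\int_J\Big(\int_{\Sigma_E(x)}v^2|u|^2dv+G_E\Big)dx .$$
We sum over $J$ and $E$ and use \eqref{sumE}. The last term of \eqref{tail} is then
$$O\Big(\theta(R)\Big(\|vu\|^2+\int G\,d\nu\Big)\Big)=O(\theta(R)\,\mathcal N),$$
with a constant independent of $R$ and $u$. Taking $R$ large finishes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{APTW} R.~Alaifari, B.~Pineau, M.~A.~Taylor and M.~Wellershoff, \emph{Cheeger's constant for the Gabor transform and ripples}, arXiv preprint, December 2025.

\bibitem{AAMN} D.~Albritton, S.~Armstrong, J.-C.~Mourrat and M.~Novack, \emph{Variational methods for the kinetic Fokker--Planck equation}, Anal. PDE 17 (2024).

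\bibitem{BGH} F.~Baudoin, M.~Gordina and D.~P.~Herzog, \emph{Gamma calculus beyond Villani and explicit convergence estimates for Langevin dynamics with singular potentials}, Arch. Ration. Mech. Anal. 241 (2021).

\bibitem{BenSaid} M.~Ben Said, \emph{Global subelliptic estimates for Kramers--Fokker--Planck operators with some class of polynomials}, J. Inst. Math. Jussieu 21 (2022).

\bibitem{BNV} M.~Ben Said, F.~Nier and J.~Viola, \emph{Quaternionic structure and analysis of some Kramers--Fokker--Planck operators}, Asymptot. Anal. 119 (2020).

\bibitem{BH} S.~G.~Bobkov and C.~Houdr\'e, \emph{Isoperimetric constants for product probability measures}, Ann. Probab. 25 (1997).

\bibitem{CLW} Y.~Cao, J.~Lu and L.~Wang, \emph{On explicit $L^2$-convergence rate estimate for underdamped Langevin dynamics}, Arch. Ration. Mech. Anal. 247 (2023).

\bibitem{CLP} F.~Chen, L.~Lov\'asz and I.~Pak, \emph{Lifting Markov chains to speed up mixing}, Proc. 31st ACM Symposium on Theory of Computing, 1999.

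\bibitem{DMS} J.~Dolbeault, C.~Mouhot and C.~Schmeiser, \emph{Hypocoercivity for linear kinetic equations conserving mass}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem{EL} A.~Eberle and F.~L\"orler, \emph{Non-reversible lifts of reversible diffusion processes and relaxation times}, Probab. Theory Related Fields, published online 2024.

\bibitem{FW} M.~I.~Freidlin and A.~D.~Wentzell, \emph{Random perturbations of Hamiltonian systems}, Mem. Amer. Math. Soc. 109 (1994).

\bibitem{HN} B.~Helffer and F.~Nier, \emph{Hypoelliptic estimates and spectral theory for Fokker--Planck operators and Witten Laplacians}, Lecture Notes in Math. 1862, Springer, 2005.

\bibitem{HHS} F.~H\'erau, M.~Hitrik and J.~Sj\"ostrand, \emph{Tunnel effect and symmetries for Kramers--Fokker--Planck type operators}, J. Inst. Math. Jussieu 10 (2011).

\bibitem{HerauNier} F.~H\'erau and F.~Nier, \emph{Isotropic hypoellipticity and trend to equilibrium for the Fokker--Planck equation with a high-degree potential}, Arch. Ration. Mech. Anal. 171 (2004).

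\bibitem{Hormander} L.~H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. 119 (1967).

\bibitem{Kramers} H.~A.~Kramers, \emph{Brownian motion in a field of force and the diffusion model of chemical reactions}, Physica 7 (1940).

\bibitem{Ledoux} M.~Ledoux, \emph{A simple analytic proof of an inequality by P.~Buser}, Proc. Amer. Math. Soc. 121 (1994).

\bibitem{Li1} W.-X.~Li, \emph{Global hypoellipticity and compactness of resolvent for Fokker--Planck operator}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 11 (2012).

\bibitem{Li2} W.-X.~Li, \emph{Compactness criteria for the resolvent of the Fokker--Planck operator}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 18 (2018).

\bibitem{Muck} B.~Muckenhoupt, \emph{Hardy's inequality with weights}, Studia Math. 44 (1972).

\bibitem{Villani} C.~Villani, \emph{Hypocoercivity}, Mem. Amer. Math. Soc. 202 (2009).

\bibitem{Wei} D.~Wei, \emph{Diffusion and mixing in fluid flow via the resolvent estimate}, Sci. China Math. 64 (2021).

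\end{thebibliography}

\end{document}
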